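\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\V}{\mathbb V}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\LL}{\mathcal L}
\newcommand{\h}{\mathfrak h}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}

\begin{document}

\title[A local criterion for big monodromy]{A local criterion for big monodromy and exponential sums for reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the connected monodromy group of the Fourier transform of a simple pure perverse sheaf on an affine space in characteristic $p\geq 7$, under two conditions which involve only general points of its support. The group is special linear, symplectic or orthogonal. Nothing is assumed about the singularities of the support, its behavior at infinity, or the rank and the ramification of the sheaf. For a support without translation symmetries, both conditions follow from a hypothesis on jets at a single point. As an application, we obtain the Sato-Tate law of hypergeometric exponential sums on a reductive group, with arbitrary irreducible twists, from a condition on the weights modulo $p$.
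\end{abstract}

\maketitle

\section*{Introduction}

Throughout, $k$ is a finite field of characteristic $p$, $\ell\neq p$ is a prime, and $\psi:k\to\Ql^*$ is a nontrivial additive character. We identify $\Ql$ with $\mathbb C$. By Deligne's equidistribution theorem, the statistics of a family of exponential sums are read off from its monodromy group. This group is expected to be as large as the symmetries of the family allow. We show that this can be decided by looking at general points of the variety over which one sums.

\subsection{Exponential sums and their monodromy}\label{setup}

Let $\V$ be a vector space of dimension $m$ over $k$, and let $X\subset\V$ be a smooth geometrically irreducible locally closed subvariety of dimension $d\geq1$, with closure $\overline X$. Let $\F$ be a geometrically irreducible lisse $\Ql$-sheaf on $X$, pure of weight $0$. For an extension $k'$ of $k$ with $q'$ elements and a linear form $A\in\V^\vee(k')$, put
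$$S(k',A)=\sum_{x\in X(k')}\mathrm{Tr}(\mathrm{Frob}_x,\F_{\bar x})\,\psi\big(\mathrm{Tr}_{k'/k}A(x)\big).$$
Let $M=\mathrm{IC}(\overline X,\F)$. Up to a constant twist, every geometrically simple pure perverse sheaf on $\V$ with support of positive dimension has this form. On a dense open subset of $\V^\vee$, the Deligne-Fourier transform of $M$ is $\mathcal H[m]$, where $\mathcal H$ is lisse and pure of weight $d$. We write $r$ for the rank of $\mathcal H$, $\Gamma\subset\mathrm{GL}_r$ for its geometric monodromy group, and $\Gamma^0$ for the identity component.

If $\overline X=c-\overline X$ for some $c\in\V(\bar k)$, we call $X$ \emph{symmetric}, and we denote by $\F'$ the inverse image of $\F^\vee$ under $x\mapsto c-x$. We call $(X,\F)$ \emph{self-dual} if $X$ is symmetric and $\F'\cong\F$. Here and in Theorem \ref{main}, isomorphisms are taken over $\bar k$ and on a dense open subset.

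\subsection{Critical points}

For $x\in X(\bar k)$, let $T_x\subset\V_{\bar k}$ be the tangent space and $N_x\subset\V_{\bar k}^\vee$ its annihilator. A form $A\in N_x$ has a critical point at $x$, with Hessian $B_{x,A}$. The second fundamental form $\II_x:T_x\times T_x\to\V_{\bar k}/T_x$ is defined by $A(\II_x(v,w))=B_{x,A}(v,w)$. We say $A$ has a \emph{Morse point} at $x$ if $B_{x,A}$ is nondegenerate. We say it has a \emph{cusp} if the kernel of $B_{x,A}$ is a line $\bar kv$ and the third derivative of $A|_X$ along $v$ is nonzero. The cusp is \emph{regular} if $\II_x(v,\cdot)$ is injective.

\begin{definition}\label{defn}
(i) We say $X$ \emph{has a cuspidal pencil} if for some $x_0\in X(\bar k)$ there is a line in $\PP(N_{x_0})$ such that every member has a Morse point or a cusp at $x_0$, and some member has a regular cusp.

(ii) We say $X$ is \emph{generically Sidon} if the following holds for general $(x,y)\in X\times X$. The only solutions in $X\times X$ of $z+w=x+y$ are $(x,y)$ and $(y,x)$. The only solutions of $z-w=x-y$ are $(x,y)$ and, when $X$ is symmetric, $(c-y,c-x)$.
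\end{definition}

The condition in (i) is open in $x_0$, so neither notion changes when $X$ is shrunk. Under (ii), no nonzero translation preserves $\overline X$, so $c$ is unique. Our principal theorem is the following.

\begin{theorem}\label{main}
Suppose $p\geq7$, and suppose $X$ is generically Sidon and has a cuspidal pencil. Then for every $\F$ we have $r\geq2$, and the following hold.
\begin{enumerate}[(i)]
\item If $(X,\F)$ is not self-dual, then $\Gamma^0=\mathrm{SL}_r$.
\item If $(X,\F)$ is self-dual, then $\Gamma^0$ is $\mathrm{Sp}_r$ or $\mathrm{SO}_r$. For constant $\F$, it is $\mathrm{Sp}_r$ when $d$ is odd and $\mathrm{SO}_r$ when $d$ is even.
\item Let $\F_1,\ldots,\F_n$ be sheaves on $X$ as in \ref{setup}. Suppose that for $i\neq j$ we have $\F_i\not\cong\F_j$, and also $\F_i\not\cong\F_j'$ if $X$ is symmetric. Then the connected monodromy group of $\bigoplus_i\mathcal H_i$ is $\prod_i\Gamma_i^0$.
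\end{enumerate}
\end{theorem}

The bound on $p$ does not depend on $X$, $\F$ or $r$. It is sharp, see Remark \ref{sharp}. Both hypotheses can be deduced from a calculation at one point.

\begin{theorem}\label{local}
Suppose $p\geq7$ and no nonzero translation preserves $\overline X_{\bar k}$. Let $x_0\in X(\bar k)$, with maximal ideal $\mathfrak m$. Suppose the functions $A-A(x_0)$ span $\mathfrak m/\mathfrak m^3$, and that they span a subspace of dimension at least $\dim(\mathfrak m/\mathfrak m^3)+2$ in $\mathfrak m/\mathfrak m^4$ (in $\mathfrak m/\mathfrak m^5$ if $d=1$). Then $X$ satisfies the hypotheses of Theorem \ref{main}.
\end{theorem}

For example, by \cite[Corollary 1.8]{SV} this covers every curve of degree less than $p$ which lies in no affine subspace of dimension $3$.

\begin{corollary}\label{ST}
Keep the hypotheses of Theorem \ref{main}. If $\Gamma^0=\mathrm{SL}_r$ (resp. $\mathrm{Sp}_r$), then as $q'\to\infty$ the numbers
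$$q'^{-d/2}\,|S(k',A)|\qquad(A\in\V^\vee(k'))$$
become distributed like $|\mathrm{Tr}(g)|$ for a Haar random $g$ in $\mathrm{SU}(r)$ (resp. $\mathrm{USp}(r)$). If $\Gamma^0=\mathrm{SO}_r$, the same holds for one of the groups $\mathrm{SO}(r)$ and $\mathrm O(r)$, along the extensions $k'$ of even degree.
\end{corollary}

\subsection{Hypergeometric exponential sums}\label{hyp}

Let $G$ be a connected reductive group of rank $n\geq1$ over $k$, and let $\rho_j:G\to\mathrm{GL}(V_j)$ $(j=1,\ldots,N)$ be representations such that $\iota=(\rho_1,\ldots,\rho_N)$ embeds $G$ in $\prod_j\mathrm{GL}(V_j)$. Take $\V=\prod_j\mathrm{End}(V_j)$ and $X=\iota(G)$. For constant $\F$ we get the hypergeometric exponential sums
$$\sum_{g\in G(k)}\psi\Big(\sum_{j=1}^N\mathrm{Tr}(A_j\rho_j(g))\Big)$$
of Fu and Li \cite{FL}, and $\mathcal H$ is generically the top weight quotient of their hypergeometric sheaf. Upper bounds for these sums are proved in \cite{AS,DL,F} for tori, and in \cite{FL,FLL} for reductive groups. We determine their distribution.

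Let $\Lambda$ be the character group of a maximal torus $T$ of $G_{\bar k}$. Let $\Pi\subset\Lambda/p\Lambda$ consist of $0$ and the weights of the $V_j$. Let $h(i)$ be the dimension of the space of functions on $\Pi$ given by polynomials of degree $\leq i$.

\begin{theorem}\label{reductive}
Suppose $p\geq7$ and
\begin{enumerate}[(a)]
\item no nonzero polynomial of degree $\leq2$ vanishes on $\Pi$;
\item $h(3)\geq h(2)+2$ if $n\geq2$, and $|\Pi|\geq5$ if $n=1$;
\item every coroot takes on $\Pi$ a value other than $0,\pm1$.
\end{enumerate}
Then $X=\iota(G)$ satisfies the hypotheses of Theorem \ref{main}. It is symmetric if and only if some central element of $G(\bar k)$ acts by $-1$ on all the weight spaces of nonzero weight.
\end{theorem}

For $n\geq2$, the three conditions hold as soon as $\Pi$ lies on no cubic hypersurface. They also hold if $G$ is absolutely simple and adjoint of rank $\geq3$ and all the roots occur among the weights. The group need not be split, and the representations need not lift to characteristic $0$. The theorem does not cover minuscule representations taken alone, nor families satisfying the homogeneity condition of \cite{FL}.

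\subsection{Earlier work}

The usual route to such results is Larsen's alternative, in which one counts \emph{all} the solutions of $x+y=z+w$ and concludes that the group is classical or finite. Katz \cite{K3} does this for spaces of functions which separate any four points. He then rules out finite groups for the space of all polynomials of degree $\leq e$, with $e\geq3$ when $p\geq7$. Forey, Fres\'an and Kowalski \cite{FFK} apply the method to Sidon subvarieties, and Katz and Tiep \cite{KT} to polynomials in one variable. Without a global hypothesis, special families of solutions may dominate the count. This obstacle is pointed out for abelian varieties in \cite{JKLM}, where birationality of sum maps is obtained as a \emph{consequence} of big monodromy. Theorem \ref{main} goes in the converse direction and computes no moment. The idea of splitting the fiber of $\mathcal H$ according to critical points goes back to Laumon's stationary phase \cite{L}. It is applied to monodromy groups by Katz \cite[Chapter 7]{K2}, and in microlocal form by Kr\"amer \cite{Kr}. The use of cubic sums against finite monodromy is borrowed from \cite{K3}.

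Here is the plan. In section 1, we attach to each critical point $x$ a subspace $L_x$ of the generic fiber of $\mathcal H$, and we locate tensor products of these subspaces by means of supports. In section 2, we show that two critical points which merge at a cusp are mixed by the monodromy of the Airy sheaf. In section 3, we combine these facts with a connectedness theorem to prove Theorem \ref{main}. In section 4, we prove Theorems \ref{local} and \ref{reductive} and Corollary \ref{ST}. The Appendix contains a normal form.

\section{Fourier transforms and nearby cycles}

From now on $p\geq7$ and we work over $\bar k$. Weights refer to models over a finite subfield, and Tate twists are omitted.

\subsection{The generic fiber}\label{generic}

Let $E$ be the function field of $\V^\vee$, $\Omega$ a separable closure, and $\mathcal G=\mathrm{Gal}(\Omega/E)$. Let $\mathbf A\in\V^\vee(E)$ be the generic linear form, and let $\LL=\mathbf A^*\LL_\psi$, where $\LL_\psi$ is the Artin-Schreier sheaf. For $K,K'\in D^b_c(\V,\Ql)$ put
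$$\omega(K)=H^0_c(\V_\Omega,K\otimes\LL),\quad K*K'=Rs_!(K\boxtimes K'),\quad K^\vee=[-1]^*\mathbb DK,$$
where $s$ is the sum map. Up to a shift, $\omega(K)$ is the generic stalk of the Fourier transform of $K$. The standard properties of that transform (\cite{KL}, \cite[1.2, 1.3]{L}) give the following.
\begin{enumerate}[(1)]
\item $\omega(K)=\omega({}^p\mathcal H^0K)$, and $\omega$ is exact on perverse sheaves. The natural map $\omega(K)\to H^0(\V_\Omega,K\otimes\LL)$ is bijective.
\item If $K$ is perverse and simple, then $\omega(K)$ is zero or an irreducible representation of $\mathcal G$. In the second case it determines $K$.
\item If $K,K'$ are perverse, then $\omega(K*K')=\omega(K)\otimes\omega(K')$ and $\omega(K^\vee)=\omega(K)^\vee$.
\item If $K$ is perverse and pure of weight $w$, then $\omega(K)$ is the fiber of a lisse sheaf pure of weight $w$.
\end{enumerate}
Put $H=\omega(M)$. Then $\Gamma$ is the Zariski closure of the image of $\mathcal G$ in $\mathrm{GL}(H)$. Its Lie algebra $\h$ is semisimple by \cite[1.3.9]{D}.

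\subsection{Local subspaces}

Let $\PP$ be the projective completion of $\V^\vee$, and let $\PP_\infty$ be the hyperplane at infinity. Fix a valuation ring $\mathcal O\subset\Omega$ over the local ring of $\PP$ at the generic point of $\PP_\infty$. Let $\kappa$ be its residue field and $\Psi$ the corresponding nearby cycle functor. For any morphism $f$ of $\bar k$-varieties there is a natural map $Rf_!\Psi\to\Psi Rf_!$, compatible with composition \cite[XIII 2.1.7]{SGA7}. In particular we have a map
$$\gamma:H^0_c(\V_\kappa,\Psi(K\otimes\LL))\to\omega(K).$$
For $z\in\V(\kappa)$, let $\delta_z$ be the skyscraper sheaf at $z$. We define $\omega_z(K)\subset\omega(K)$ to be the image under $\gamma$ of the classes supported at $z$, that is, of
\begin{equation}\label{supp}
\mathrm{Hom}(\delta_z,\Psi(K\otimes\LL)).
\end{equation}
The group (\ref{supp}) is functorial in $K$, and it depends only on the restriction of $K$ to an open subset of $\V_{\bar k}$ containing $z$.

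\begin{lemma}\label{product}
For perverse $K,K'$ and $x,y\in\V(\kappa)$, we have
$$\omega_x(K)\otimes\omega_y(K')\subset\omega_{x+y}(K*K').$$
\end{lemma}

\begin{proof}
We have $\LL\boxtimes\LL=s^*\LL$. So the external product of classes supported at $x$ and $y$ is a morphism $\delta_{(x,y)}\to\Psi((K\boxtimes K')\otimes s^*\LL)$. Applying $Rs_!$ and composing with $Rs_!\Psi\to\Psi Rs_!$, we get a morphism $\delta_{x+y}\to\Psi((K*K')\otimes\LL)$. Its image under $\gamma$ is the tensor product of the images of the two classes, since $\gamma$ is compatible with external products and with composition.
\end{proof}

\begin{lemma}\label{mainpart}
Let $K,K'$ be perverse and pure, with weights adding up to $w$. Suppose $K*K'$ is supported on an irreducible closed set $W$, and that on a dense open subset of $W$ it equals $\mathcal E[\dim W]$, with $\mathcal E$ lisse and pure of weight $w-\dim W$. Let $D=\mathrm{IC}(W,\mathcal E)$. Then $\omega(D)$ is a sum of isotypic components of the semisimple representation $\omega(K)\otimes\omega(K')$. It contains $\omega_z(K*K')$ for every $z\in W(\kappa)$ lying over the generic point of $W$.
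\end{lemma}

\begin{proof}
The perverse sheaf $Q={}^p\mathcal H^0(K*K')$ has weights $\leq w$. Let $Q'\subset Q$ be the part of weights $<w$. Since $\omega(Q)=\omega(K)\otimes\omega(K')$ is pure of weight $w$, we have $\omega(Q')=0$. By \cite[5.3.8]{BBD}, $Q/Q'$ is semisimple. So $Q/Q'=D\oplus D'$, where $D'$ has smaller support. The first assertion now follows from \ref{generic} (2). The morphisms
$$K*K'\leftarrow{}^p\tau_{\leq0}(K*K')\to Q\to Q/Q'\leftarrow D$$
are isomorphisms near $z$, so they induce bijections on (\ref{supp}). The first three also induce bijections on $\omega$. Hence $\omega_z(K*K')=\omega_z(D)\subset\omega(D)$.
\end{proof}

\subsection{Critical points at infinity}\label{crit}

Until the end of section 3, we assume $X$ has a cuspidal pencil. Let
$$\mathcal C=\{(x,a)\in X\times\PP_\infty:\ a\in\PP(N_x)\}.$$
This is a projective bundle over $X$, so it is smooth and irreducible of dimension $m-1$. The projection $\mathcal C\to\PP_\infty$ is \'etale exactly at the Morse points. Such points exist. Indeed, if $A$ has a regular cusp at $x_0$ with kernel $\bar kv$, then $B_{x_0,A'}(v,v)\neq0$ for some $A'\in N_{x_0}$, and a general $A+\epsilon A'$ has a Morse point at $x_0$.

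Let $\Sigma\subset X(\kappa)$ be the fiber of $\mathcal C$ over the geometric generic point $\mathrm{Spec}\,\kappa$ of $\PP_\infty$. It is a finite nonempty set of Morse points, and the decomposition group of $\mathcal O$ permutes it transitively. For $x\in\Sigma$ put
$$L_x=\omega_x(M)\subset H,\qquad L_x^*=\omega_{-x}(M^\vee)\subset H^\vee.$$
In general the $L_x$ do not span $H$, since the boundary of $X$ also contributes. We will need no information about that contribution.

Let $\mathcal K$ be the extension by zero to $X\times\PP$ of the complex $\F[d]\otimes\LL_\psi(A(x))$ on $X\times\V^\vee$. Near a point of $\PP_\infty$, write $A(x)=f/\tau$, where $\tau$ is a local equation of $\PP_\infty$ and $f$ is a regular function.

\begin{lemma}\label{morse}
(i) $\mathcal K$ is universally locally acyclic over $\PP$ outside $\mathcal C$.

(ii) For $x\in\Sigma$, the stalk $\Psi_x$ of $\Psi(M\otimes\LL)$ at $x$ is concentrated in degree $0$ and has dimension $\mathrm{rank}\,\F$. The restriction map $H\to\Psi_x$ is bijective on $L_x$ and zero on $L_y$ for $y\neq x$. The space $L_x^*$ consists of the linear forms on $H$ which factor through this map.
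\end{lemma}

\begin{proof}
(i) Over $\V^\vee$ the complex is lisse. By \cite[1.3.1.2]{L}, the extension by zero of $\LL_\psi(u/\tau)$ to the $(u,\tau)$-plane is universally locally acyclic over the $\tau$-line. Along $(X\times\PP_\infty)-\mathcal C$, the function $f$ is smooth relative to $\PP$, so (i) follows by smooth pullback.

(ii) By (i), $x$ is an isolated point of the support of $\Psi(M\otimes\LL)$. \'Etale locally at $x$, the sheaf $\F$ is constant and $f=f_0+v_1^2+\cdots+v_d^2$, with $f_0$ a function on the base. In one variable, the nearby cycles of $\LL_\psi(v^2/\tau)$ at $0$ are the local Fourier transform of the quadratic character. This has rank one and lies in degree one \cite[2.4.3]{L}. The first assertion follows by the K\"unneth formula \cite[4.7]{I}. The composite
$$H^0_c(\V_\kappa,\Psi(M\otimes\LL))\xrightarrow{\ \gamma\ }H\to H^0(\V_\kappa,\Psi(M\otimes\LL))$$
is the map which forgets supports, so it is the identity on the direct summand $\bigoplus_{x\in\Sigma}\Psi_x$. This gives the second assertion. Finally, $\Psi$ commutes with duality \cite[4.2]{I}, and $\mathbb D(M\otimes\LL)=[-1]^*(M^\vee\otimes\LL)$. So the second arrow is the transpose of the map $\gamma$ for $M^\vee$, which gives the last assertion.
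\end{proof}

In particular, $L_x^*$ is dual to $L_x$ and annihilates $L_y$ for $y\neq x$.

\section{Calculation at a cusp}

\subsection{}\label{place}

Let $(x_0,a)\in\mathcal C(\bar k)$ be a Morse point or a cusp, and let $R$ be the henselization of $\mathcal O_{\PP,a}$. Let $x\in\Sigma$. It defines an embedding of the function field of $\mathcal C$ in $\kappa$, which we extend to the henselization of $\mathcal O_{\mathcal C,(x_0,a)}$. Since $\mathcal O$ is henselian, the resulting map $R\to\kappa$ lifts to an embedding $R\to\mathcal O$ over $\mathcal O_{\PP,a}$. With this choice, $x$ specializes to $x_0$. Put
$$\mathcal G_a=\mathrm{Gal}(\Omega/\mathrm{Frac}\,R),$$
and let $\h_a\subset\h$ be the Lie algebra of the Zariski closure of its image. We call a pair $(x,y)\in\Sigma\times\Sigma$ \emph{generic} if it lies over the generic point of $X\times X$.

\begin{proposition}\label{cusp}
(i) If $(x_0,a)$ is a Morse point, then $L_x^*$ is stable under $\mathcal G_a$.

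(ii) If it is a cusp, then exactly one other point $y\in\Sigma$ specializes to $x_0$. The space $L_x^*\oplus L_y^*$ is stable under $\mathcal G_a$, and it is generated by $L_x^*$ as an $\h_a$-module.

(iii) If the cusp is regular, then $(x,y)$ is generic and $T_x\cap T_y=0$.
\end{proposition}

\begin{proof}
The Milnor number at $x_0$ is $1$ or $2$. So the set $\Sigma_0$ of points of $\Sigma$ specializing to $x_0$ is $\{x\}$ in case (i) and $\{x,y\}$ in case (ii). Let $Y$ be the henselization of $X\times\PP$ at $(x_0,a)$, and put
$$\Psi_0=R\Gamma(Y\otimes_R\Omega,\mathcal K).$$
We use Deligne's theorem on nearby cycles over a general base (\cite[6.1]{O}, \cite[Proposition 2.8]{S}). It applies to a complex which is locally acyclic outside a closed set quasi-finite over the base, and hence to $\mathcal K$ near $(x_0,a)$ by Lemma \ref{morse} (i). It says that nearby cycles commute with all base changes, and that there is a distinguished triangle
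$$R\Gamma(Y\otimes_R\kappa,\mathcal K)\to\Psi_0\to\bigoplus_{z\in\Sigma_0}\Phi_z\to,$$
where $\Phi_z$ denotes the vanishing cycles at $z$. As $\mathcal K$ is zero over $\PP_\infty$, the first term vanishes and $\Phi_z=\Psi_z$. So restriction gives
\begin{equation}\label{split}
\Psi_0\cong\bigoplus_{z\in\Sigma_0}\Psi_z.
\end{equation}
The restriction map $H\to\Psi_0$ is $\mathcal G_a$-equivariant. By Lemma \ref{morse} (ii), its transpose identifies $\Psi_0^\vee$ with $\bigoplus_{z\in\Sigma_0}L_z^*$. This proves the stability assertions.

Now suppose we have a cusp. By Lemma \ref{normalform}, there are coordinates on $Y$ over $R$ in which
$$f=f_0+u^3+\beta u+v_2^2+\cdots+v_d^2,\qquad f_0\in R,\quad\beta\in\mathfrak m_R.$$
Since $x\neq y$, the element $\beta$ is not divisible by $\tau$. Let $f^{\mathrm{mod}}$ be the polynomial on $\mathbb A^d_R$ given by the same formula. The group $\Psi_0$ and the decomposition (\ref{split}) depend only on $(Y,\mathcal K|_Y)$. So we have an equivariant restriction map
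\begin{equation}\label{model}
\F_{x_0}\otimes H^d\big(\mathbb A^d_\Omega,\LL_\psi(f^{\mathrm{mod}}/\tau)\big)\to\Psi_0.
\end{equation}
It is surjective by the argument of Lemma \ref{morse} (ii). Both sides have dimension $2\,\mathrm{rank}\,\F$, so it is bijective. Each summand in (\ref{split}) is the tensor product of $\F_{x_0}$ with a line.

Rescale $u$ by $\tau^{1/3}$ and the $v_i$ by $\tau^{1/2}$. On an open subgroup of $\mathcal G_a$, the second factor on the left of (\ref{model}) becomes
$$H^1\big(\mathbb A^1_\Omega,\LL_\psi(u^3+bu)\big),\qquad b=\beta\tau^{-2/3}.$$
This is the fiber at $b$ of the Airy sheaf, whose connected geometric monodromy group is $\mathrm{SL}_2$ for $p\geq7$ by \cite[Theorem 19]{K1}.

We claim that $\mathcal G_a$ has open image in the absolute Galois group of $\bar k(b^3)$. The elements $\beta^3$ and $\tau^2$ are coprime nonunits of the regular local ring $R$. So the blowup of the ideal $(\beta^3,\tau^2)$ has closed fiber $\PP^1$, with coordinate $b^3$. Let $R'$ be a local ring of the normalized blowup above the generic point of this line. It contains $\bar k(b^3)$, and its residue field is finite over $\bar k(b^3)$. The algebraic closure of $\bar k(b^3)$ in $\mathrm{Frac}\,R$ lies in $R'$, so it embeds in this residue field. The claim follows. Hence the image of $\h_a$ in $\mathrm{End}(\Psi_0)$ contains $1\otimes\mathfrak{sl}_2$, and (ii) is proved.

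For (iii), let $\xi_0\subset X$ be the critical scheme of $a$ at $x_0$. It has length $2$, and its tangent direction is the kernel $\bar kv$ of the Hessian. For $\xi\in\mathrm{Hilb}^2(X)$, consider the map
$$\V^\vee\to H^0(\xi,\Omega_X^1|_\xi),\qquad A\mapsto\mathrm dA|_\xi,$$
whose target has dimension $2d$. It is surjective at $\xi_0$ because $\II_{x_0}(v,\cdot)$ is injective. So it is surjective for general $\xi$, which means that the tangent spaces at two general points meet in $0$. Moreover, near $(\xi_0,a)$ the variety
$$\{(\xi,[A])\in\mathrm{Hilb}^2(X)\times\PP_\infty:\ \mathrm dA|_\xi=0\}$$
is a projective bundle over $\mathrm{Hilb}^2(X)$, of total dimension $m-1$. It is quasi-finite over $\PP_\infty$ at $(\xi_0,a)$, so it dominates $\PP_\infty$. The generic point of its henselization at $(\xi_0,a)$ therefore gives a generic pair of points of $\Sigma_0$.
\end{proof}

\section{The monodromy group}

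In this section we assume the hypotheses of Theorem \ref{main}.

\subsection{}\label{Hpm}

Let $W_\pm$ be the closure of the image of $s_\pm:X\times X\to\V$, $(x,y)\mapsto x\pm y$. By Proposition \ref{cusp} (iii), $s_\pm$ is finite \'etale over a dense open subset of $W_\pm$. We may assume this subset avoids the image of $(\overline X\times\overline X)-(X\times X)$, which has dimension less than $2d$. On these open subsets we have
$$M*M=s_{+*}(\F\boxtimes\F)[2d],\qquad M*M^\vee=s_{-*}(\F\boxtimes\F^\vee)[2d].$$
Let $D_+$ and $D_-$ be the intermediate extensions. By Lemma \ref{mainpart},
$$H_+=\omega(D_+)\subset H\otimes H,\qquad H_-=\omega(D_-)\subset H\otimes H^\vee=\mathrm{End}(H)$$
are sums of isotypic components. By Lemmas \ref{product} and \ref{mainpart}, for every generic pair $(x,y)$ we have
\begin{equation}\label{key}
L_x\otimes L_y\subset H_+,\qquad L_x\otimes L_y^*\subset H_-.
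\end{equation}

The sheaves $\F\boxtimes\F$ and $\F\boxtimes\F^\vee$ are irreducible. The Sidon condition says that $s_+$ has degree $2$, and that $s_-$ has degree $1$ unless $X$ is symmetric. In the symmetric case, $s_-$ is generically the quotient by $(x,y)\mapsto(c-y,c-x)$, and this involution carries $\F\boxtimes\F^\vee$ to $\F'\boxtimes\F'^\vee$. Consequently $H_+$ and $H_-$ have length at most $2$, and $H_-$ is irreducible unless $(X,\F)$ is self-dual.

Translating $X$ twists $H$ by a character of finite order. So in the self-dual case we may and do assume $c=0$. Then $M\cong M^\vee$. Hence $H$ has an invariant nondegenerate form $(\cdot,\cdot)$, symmetric or alternating, which identifies $L_x^*$ with $L_{-x}$. Let $\mathfrak s$ be the Lie algebra of its isometry group in the self-dual case, and let $\mathfrak s=\mathfrak{sl}(H)$ otherwise. We have $\h\subset\mathfrak s$, and we want to prove equality.

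\begin{proposition}\label{diag}
The representation $\mathfrak a=H_-\cap\mathfrak s$ is irreducible and is contained in $\h$. For every $x\in\Sigma$ and every nonzero $\lambda\in L_x^*$, it contains an element conjugate to $\mathrm{diag}(1,-1,0,\ldots,0)$ for which $\lambda$ is an eigenvector with eigenvalue $-1$.
\end{proposition}

\begin{proof}
Apply \ref{place} to $x$ and a regular cusp. By Proposition \ref{cusp}, we get a generic pair $(x,y)$, and $\h_a$ preserves $L_x^*\oplus L_y^*$ but not $L_x^*$. So some element of $\h_a$ carries an element of $L_x^*$ to a form which does not vanish on $L_y$. In other words, $\h$ is not orthogonal to $L_y\otimes L_x^*$ for the trace form on $\mathrm{End}(H)$. By (\ref{key}), there is a nonzero $\mathcal G$-map $\h\to H_-^\vee$. As $D_-^\vee\cong D_-$ and $H_-$ is a sum of isotypic components, we get
\begin{equation}\label{meets}
\h\cap H_-\neq0.
\end{equation}
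Choose $u\in L_x$, $w\in L_y$ and $\nu\in L_y^*$ with $\lambda(u)=\nu(w)=1$.

If $(X,\F)$ is not self-dual, then $H_-$ is irreducible, so $\mathfrak a=H_-\subset\h$. Being $\Gamma$-stable, $\mathfrak a$ is an ideal of $\h$. It contains $u\otimes\nu$ and $w\otimes\lambda$, and their bracket $u\otimes\lambda-w\otimes\nu$ is the required element.

In the self-dual case, let $e\mapsto e^\dagger$ be the adjoint. It commutes with $\mathcal G$, so it preserves $H_-$. The elements $u\otimes\nu$ and $(u\otimes\nu)^\dagger$ are linearly independent, since their images lie in $L_x$ and $L_{-y}$. So both eigenspaces of $\dagger$ on $H_-$ are nonzero, and hence irreducible. One of them is $\mathfrak a$, and by (\ref{meets}) it is an ideal of $\h$.

Let $u'\in L_{-x}$ and $w'\in L_{-y}$ correspond to $\lambda$ and $\nu$. Then $\langle u,u'\rangle$ and $\langle w,w'\rangle$ are orthogonal hyperbolic planes. All four pairs $(\pm x,\pm y)$ are generic. So by (\ref{key}), $\mathfrak a$ contains $e-e^\dagger$ for every $e$ which maps the second plane to the first and kills the orthogonal complement of the second. These elements generate the Lie algebra $\mathfrak{so}_4$ or $\mathfrak{sp}_4$ of the sum of the two planes. That algebra contains the element which sends $u$ to $u$ and $u'$ to $-u'$, and kills $\langle u,u'\rangle^\perp$.
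\end{proof}

\begin{proposition}\label{irred}
$H$ is an irreducible $\h$-module.
\end{proposition}

\begin{proof}
The group $\mathcal G$ permutes the $\h$-isotypic components of $H^\vee$ transitively. Fix $x\in\Sigma$. By Proposition \ref{diag}, each nonzero $\lambda\in L_x^*$ spans an eigenspace of an element of $\h$. So it lies in a single isotypic component, and this component is irreducible. A vector space is not a finite union of proper subspaces, so $L_x^*$ lies in one irreducible isotypic component $H_1$. Let $E_1\subset\Omega$ be the fixed field of the stabilizer of $H_1$, and let $\pi:Z\to\PP$ be the normalization of $\PP$ in $E_1$. We must show that $\deg\pi=1$.

The stabilizer of $x$ in the decomposition group of $\mathcal O$ preserves $L_x^*$, and hence $H_1$. It contains the inertia group, and the residue field of its fixed field is the function field of $\mathcal C$. So the center of $\mathcal O$ on $Z$ defines a rational map $\phi$ from $\mathcal C$ to $Z$ over $\PP$. Since $\mathcal C$ is smooth and $\pi$ is finite, $\phi$ is a morphism.

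Let $(x_0,a)\in\mathcal C(\bar k)$ be a Morse point or a cusp, and choose $R\subset\mathcal O$ as in \ref{place}. By Proposition \ref{cusp}, $\mathcal G_a$ maps $L_x^*$ into the $\h$-module generated by $L_x^*$, which is $H_1$. So $\mathcal G_a$ preserves $H_1$, that is, $E_1\subset\mathrm{Frac}\,R$. This inclusion gives a section of $\pi$ over $\mathrm{Spec}\,R$. It passes through $\phi(x_0,a)$ because $x$ specializes to $x_0$. As $Z$ is normal, $\pi$ is \'etale at $\phi(x_0,a)$.

Now let $l\subset\PP(N_{x_0})\subset\PP$ be the line of a cuspidal pencil. The curve $l'=\phi(\{x_0\}\times l)$ maps isomorphically onto $l$, and $\pi$ is \'etale at all its points. So $l'$ is open and closed in $\pi^{-1}(l)$. But the inverse image of a line under a surjective morphism from a complete irreducible variety to a projective space is connected \cite[Theorem 2.1]{FuL}. Hence $\pi^{-1}(l)=l'$ and $\deg\pi=1$.
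\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
A generic pair exists, so $r\geq2$, and $r\geq4$ in the self-dual case. By a theorem of Kostant \cite[Theorem 1.2]{K2}, an irreducible semisimple subalgebra of $\mathfrak{gl}_r$ containing $\mathrm{diag}(1,-1,0,\ldots,0)$ is $\mathfrak{sl}_r$, $\mathfrak{sp}_r$ or $\mathfrak{so}_r$. This applies to $\h$ by Propositions \ref{diag} and \ref{irred}.

(i) Take $u,w,\nu$ as in the proof of Proposition \ref{diag}. The algebra $\h$ contains the rank one element $u\otimes\nu$, so it is not $\mathfrak{so}_r$. Suppose $r>2$ and $\h$ is the algebra of a symplectic form $\theta$. Then $\nu$ is proportional to $\theta(u,\cdot)$, so $\theta(u,w)\neq0$. Under $\Gamma$, the space $\wedge^2H$ is the sum of two non-isomorphic irreducible representations, namely $\ker\theta$ and a line spanned by a nondegenerate bivector. The vector $u\wedge w$ lies in neither. On the other hand, by (\ref{key}), $H_+$ contains $u\otimes w+w\otimes u$ and $u\otimes w-w\otimes u$. As $H_+$ has length at most $2$, the representation $H_+\cap\wedge^2H$ is irreducible, and it contains $u\wedge w$. This contradiction shows that $\h=\mathfrak{sl}_r$.

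(ii) Here $\h\subset\mathfrak s$, so $\h=\mathfrak s$. For constant $\F$, the invariant form is $(\alpha,\beta)=\langle\alpha,[-1]^*\beta\rangle$, where $\langle\cdot,\cdot\rangle$ is the intersection pairing between $\mathrm{IH}^d_c(\overline X_\Omega,\LL)$ and $\mathrm{IH}^d_c(\overline X_\Omega,\LL^{-1})$. The intersection pairing is $(-1)^d$-symmetric and is preserved by the involution $[-1]$. So $(\cdot,\cdot)$ is $(-1)^d$-symmetric.

(iii) No proper ideal of $\mathfrak s$ contains $\mathrm{diag}(1,-1,0,\ldots,0)$. So for each $i$ we have $\h_i=\mathfrak a_i=\omega(D_i)$, where $D_i$ is a simple summand of the sheaf $D_-$ attached to $\F_i$. Generically, $s_-^*D_i[-2d]$ is either $\F_i\boxtimes\F_i^\vee$ or its direct sum with $\F_i'\boxtimes\F_i'^\vee$. By our assumption and \ref{generic} (2), the $\h_i$ are pairwise non-isomorphic irreducible representations of $\mathcal G$. The monodromy Lie algebra of $\bigoplus_i\mathcal H_i$ is a subrepresentation of $\bigoplus_i\h_i$ which maps onto each summand. So it is the whole sum.
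\end{proof}

\begin{remark}\label{sharp}
The twisted cubic $\{(u,u^2,u^3)\}$ satisfies both conditions of Definition \ref{defn} for $p\geq5$. For $p=5$ and constant $\F$ its monodromy group is finite, since that of the Airy sheaf is finite \cite{K4}. So the bound $p\geq7$ cannot be lowered. The Sidon condition alone is not enough in any characteristic. The surface $\{(t,t^2,u,ut,\ldots,ut^e)\}$, $e\geq2$, is generically Sidon for odd $p$. Its sums have the form $q'\sum_{g(t)=0}\psi(\mathrm{Tr}_{k'/k}f(t))$ with $\deg g\leq e$, and their monodromy group is finite.
\end{remark}

\section{Application to exponential sums}

\begin{lemma}\label{pencil}
Let $x_0\in X(\bar k)$, and suppose $\II_{x_0}(v,w)\neq0$ for all nonzero $v,w$. Suppose there are $v\neq0$ and $A\in N_{x_0}$ such that $B_{x_0,A}(v,\cdot)=0$ and the third derivative of $A|_X$ along $v$ is nonzero. Then $X$ has a cuspidal pencil.
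\end{lemma}

\begin{proof}
Consider
$$I=\{([v],A)\in\PP(T_{x_0})\times N_{x_0}:\ B_{x_0,A}(v,\cdot)=0\}.$$
By the first hypothesis, $I$ is a vector bundle over $\PP(T_{x_0})$, of total dimension $\dim N_{x_0}-1$. Its image in $N_{x_0}$ is the zero set $\Delta$ of $\det B_{x_0,A}$, which has codimension at most one. So $\Delta$ is an irreducible hypersurface, and at its general point the Hessian has a one-dimensional kernel. The third derivative along $v$ is nonzero somewhere on $I$, hence on a dense open subset. So a general point of $\Delta$ has a cusp at $x_0$, necessarily regular. A general line in $\PP(N_{x_0})$ meets $\PP(\Delta)$, and does so only at such points.
\end{proof}

\begin{lemma}\label{selfadjoint}
Assume the hypothesis on jets in Theorem \ref{local}. Let $(x,y)\in X\times X$ be general, and fix a sign. An endomorphism of $T_x\oplus T_y$ which is self-adjoint for all the forms
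$$B_{x,A}\oplus\pm B_{y,A}\qquad(A\in N_x\cap N_y)$$
preserves each summand and acts on it by a scalar.
\end{lemma}

\begin{proof}
Choose \'etale coordinates $t$ centered at $x_0$. Choose linear forms whose leading terms are the monomials of degrees $1$ and $2$ together with two independent cubic forms $c_1,c_2$ (together with $t^3,t^4$ if $d=1$). We use only their span. Take the points $t=0$ and $t=\epsilon v$ over $\bar k((\epsilon))$, substitute $t=\epsilon s$, and divide each function by $\epsilon^e$, where $e$ is the degree of its leading term. At $\epsilon=0$ we obtain the leading terms themselves, at the points $s=0$ and $s=v$. Polynomials of degree $\leq2$ already have arbitrary differentials at these two points. So the functions critical at both points form a vector bundle over $\bar k[[\epsilon]]$, and by semicontinuity it suffices to treat $\epsilon=0$.

If $d=1$, the two second derivatives can be prescribed independently, and we are done. Suppose $d\geq2$. We have $\mathrm dc_1\wedge\mathrm dc_2\neq0$. Otherwise Euler's formula would give $\mathrm d(c_1/c_2)=0$, which is impossible since $p>3$. Regard $c_i$ as a symmetric trilinear form, and put $C_i=c_i(v,\cdot,\cdot)$ and $g_i=C_i(v,\cdot)$. Choose $v$ so that $g_1,g_2$ are independent and $g_1(v)g_2(v)\neq0$. The functions $l^2$, for $l$ linear with $l(v)=0$, and $c_i(s,s,s)-\frac32C_i(s,s)$ are critical at $0$ and $v$. Up to scalars, their pairs of Hessians are
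$$(l\otimes l,\ l\otimes l)\qquad\hbox{and}\qquad(-C_i,\ C_i).$$

Write the endomorphism as a block matrix $(P_{ij})$. It is self-adjoint for $B\oplus\pm B'$ if and only if $BP_{11}$ and $B'P_{22}$ are symmetric and $BP_{12}=\pm P_{21}^tB'$. The pairs of the first kind show that
$$P_{jj}=e_j+m_j(\cdot)v,\qquad P_{12}=e+m(\cdot)v,\qquad\pm P_{21}=e+m'(\cdot)v$$
for scalars $e_j,e$ and linear forms $m_j,m,m'$. The pairs of the second kind show that $g_i\otimes m_j$ is symmetric for $i=1,2$, so $m_j=0$. They also give
$$2eC_i+g_i\otimes m+m'\otimes g_i=0\qquad(i=1,2).$$
Putting $v$ in the first argument, we see that $m$ is a multiple of both $g_1$ and $g_2$. So $m=0$. Likewise $m'=0$, and then $e=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Every symmetric form is a Hessian at $x_0$, and some $A-A(x_0)$ has a cubic leading term. So Lemma \ref{pencil} gives a cuspidal pencil. By Proposition \ref{cusp} (iii), $s_\pm$ is generically \'etale onto $W_\pm$.

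Let $(x,y)$ be a geometric generic point of $X\times X$, and suppose $z\pm w=x\pm y$. Since $\dim W_\pm=2d$, the point $(z,w)$ is also generic. The tangent space of $W_\pm$ at $x\pm y$ is
$$T_x\oplus T_y=T_z\oplus T_w.$$
For a form $A$ which vanishes on it, the Hessian of $A|_{W_\pm}$ equals both $B_{x,A}\oplus\pm B_{y,A}$ and $B_{z,A}\oplus\pm B_{w,A}$. So Lemma \ref{selfadjoint} applies to the projection onto $T_z$ along $T_w$, and $(T_z,T_w)$ is $(T_x,T_y)$ or $(T_y,T_x)$. The Gauss map $x\mapsto T_x$ is generically finite, because its differential $v\mapsto\II_x(v,\cdot)$ is injective at $x_0$.

In the first case, $z$ is algebraic over $\bar k(x)$ and $w$ is algebraic over $\bar k(y)$. So $z-x=\pm(y-w)$ is algebraic over both fields, hence constant. Translation by this constant preserves $\overline X$, so $(z,w)=(x,y)$. In the second case with the sign $+$, the same argument gives $(z,w)=(y,x)$. In the second case with the sign $-$, it shows that $c=z+y=w+x$ is constant, and then $\overline X=c-\overline X$.
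\end{proof}

\begin{proof}[Proof of Theorem \ref{reductive}]
We regard $G$, $T$ and their Lie algebras $\mathfrak g$, $\mathfrak t$ as subsets of the algebra $\V$.

We first check that $T$ satisfies the hypotheses of Theorem \ref{local}. Let $\mathfrak m$ be the maximal ideal of $T$ at $1$. For $i<p$, the dual of $\mathfrak m/\mathfrak m^{i+1}$ consists of the polynomials in $\mathfrak t$ of degree $\leq i$ without constant term. Such a polynomial takes on the character $\mu$ its value at $\mu\bmod p$. So the linear forms span a subspace of dimension $h(i)-1$ in $\mathfrak m/\mathfrak m^{i+1}$, and (a) and (b) give the hypothesis on jets.

The translations preserving $\overline T$ form a closed subgroup of $\V$, stable under multiplication by $T$. A vector $v$ in its Lie algebra is tangent to $T$ everywhere, so $\II(v,\cdot)=0$ and $v=0$. The subgroup is therefore finite, hence fixed by $T$, so its elements vanish on the weight spaces of nonzero weight. They also vanish on the zero weight space, where $T$ acts trivially. Thus the subgroup is trivial, and $T$ is generically Sidon.

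Next we apply Lemma \ref{pencil} to $G$ at $1$. We have $\II_1(\xi,\eta)=\xi\eta\bmod\mathfrak g$. Suppose $\xi\eta\in\mathfrak g$ for some nonzero $\xi,\eta\in\mathfrak g$. By the Borel fixed point theorem, we may assume $\xi$ and $\eta$ are eigenvectors of a Borel subgroup containing $T$. Since $p\geq5$, each of them is then either a central element lying in $\mathfrak t$, or the highest root vector $E_\alpha$ of a simple factor. Write $H_\alpha=[E_\alpha,E_{-\alpha}]$ for the coroot. There are four cases.
\begin{enumerate}[(1)]
\item If $\xi,\eta\in\mathfrak t$, then $\xi\eta\in\mathfrak t$, contrary to (a).
\item If $\xi$ is central and $\eta=E_\alpha$, then $(\xi-e)E_\alpha=0$ for a scalar $e$. Bracketing with $E_{-\alpha}$ gives $(\xi-e)H_\alpha=0$, contrary to (a).
\item If $\xi=E_\alpha$ and $\eta=E_\beta$ belong to different factors, then $E_\alpha E_\beta=0$, since $\alpha+\beta$ is not a weight of $\mathfrak g$. Bracketing with $E_{-\alpha}$ and $E_{-\beta}$ gives $H_\alpha H_\beta=0$, contrary to (a).
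\item If $\xi=\eta=E_\alpha$, then $E_\alpha^2=0$, and by conjugation $E_{-\alpha}^2=0$. Bracketing shows that $H_\alpha$ anticommutes with $E_{\pm\alpha}$, so $H_\alpha E_{\pm\alpha}=\pm E_{\pm\alpha}$. Hence $H_\alpha^3=H_\alpha$, contrary to (c).
\end{enumerate}
This verifies the first hypothesis of the lemma. For the second, take a linear form $A$ such that $(A-A(1))|_T$ has a cubic leading term. We may assume $A$ is invariant under conjugation by $T$, so that it kills $E_\alpha$ and $\mathfrak tE_\alpha$ for every root $\alpha$. Then $A\in N_1$, we have $B_{1,A}(v,\cdot)=0$ for all $v\in\mathfrak t$, and the third derivative along a general $v\in\mathfrak t$ is nonzero. So $G$ has a cuspidal pencil. In particular, $s_\pm$ is generically finite on $G\times G$.

Suppose $T$ is symmetric. The element $c$ is unique, hence fixed under multiplication by $T$. So $\zeta=c-1\in\overline T$ acts by $1$ on the zero weight space and by $-1$ on the other weight spaces. Being invertible, it lies in $T$. We claim that $\zeta$ is central. If $\alpha(\zeta)\neq1$ for a root $\alpha$, then no two nonzero weights differ by $\alpha$. If $\mu$ is a weight with $\mu(H_\alpha)\neq0$, then $\mu+\alpha$ or $\mu-\alpha$ is a weight, so $\mu=\pm\alpha$. Thus $\Pi$ lies in the union of $\{\pm\alpha\}$ and the hyperplane $H_\alpha=0$. This contradicts (a) if $n\geq2$, and (b) if $n=1$. So $\zeta$ is central. The zero weight space is then a direct summand on which $G$ acts trivially, and $c-g=\zeta g$ for all $g\in G$. Conversely, any central element as in the theorem makes $G$ symmetric, by the same formula.

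Finally, the pairs $(gxg',gyg')$ with $g,g'\in G$ and $(x,y)$ general in $T\times T$ are dense in $G\times G$. So it suffices to verify the Sidon condition at such $(x,y)$. The fiber of $s_\pm$ through $(x,y)$ is finite and stable under conjugation by $T$. Its points therefore commute with $T$, and so lie in $T\times T$. Since $T$ is generically Sidon, they are the solutions allowed in Definition \ref{defn}. This also shows that $G$ is symmetric only if $T$ is.
\end{proof}

\begin{remark}
Suppose $G$ is absolutely simple and adjoint of rank $\geq3$, and all the roots are weights. Let $x_i$ be the coordinates on $\Lambda$ with respect to the simple roots $\alpha_i$. A polynomial of degree $\leq2$ which vanishes at $0$ and at the roots is a quadratic form. It vanishes on the sum of the simple roots along each path of the Dynkin diagram, so it is zero. If $\alpha_1,\alpha_2,\alpha_3$ is a path, then the odd functions $x_1^2x_2$ and $x_2^2x_3$ vanish at the simple roots and are independent on $\{\alpha_1+\alpha_2,\alpha_2+\alpha_3\}$. So they are independent modulo polynomials of degree $\leq2$. Also $\alpha(H_\alpha)=2$. Hence (a), (b) and (c) hold for every $p\geq7$.
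\end{remark}

\begin{proof}[Proof of Corollary \ref{ST}]
The restriction of $M$ to $\overline X-X$ has weights $\leq d$ and lies in perverse degrees $\leq-1$. So its perverse cohomology sheaves have weights $\leq d-1$. By \ref{generic} (4) and the trace formula, there is a dense open subset $U\subset\V^\vee$ such that
$$S(k',A)=(-1)^d\,\mathrm{Tr}(\mathrm{Frob}_A,\mathcal H_{\bar A})+O(q'^{(d-1)/2})$$
uniformly in $k'$ and $A\in U(k')$. The complement of $U$ has density $O(1/q')$. The sheaf $\mathcal H\otimes\mathcal H^\vee$ is pure of weight $0$, and its trace function is $q'^{-d}|\mathrm{Tr}(\mathrm{Frob}_A,\mathcal H_{\bar A})|^2$. Its geometric and arithmetic monodromy groups lie between the image of $\Gamma^0$ in $\mathrm{PGL}_r$ and the normalizer of that image. The image has index $1$ in its normalizer for $\mathrm{SL}_r$ and $\mathrm{Sp}_r$, and index at most $2$ for $\mathrm{SO}_r$. So the two groups agree, in the last case after a quadratic extension of $k$. We conclude by \cite[3.5.3]{D}.
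\end{proof}

\section{Appendix}

The following is the familiar versal deformation of a cusp. We include a proof because we need it over a henselian base, without completion.

\begin{lemma}\label{normalform}
Let $R$ be a strictly henselian noetherian local ring in which $6$ is invertible, and let $R'$ be the henselization of $\mathbb A^d_R$ at the origin of the closed fiber. Let $f\in R'$ be a function whose reduction modulo $\mathfrak m_R$ has a cusp at the origin. Then in suitable coordinates
$$f=f_0+u^3+\beta u+v_2^2+\cdots+v_d^2,\qquad f_0\in R,\quad\beta\in\mathfrak m_R.$$
\end{lemma}

\begin{proof}
The Morse lemma with parameters reduces us to $d=1$. Then $R'/(f')$ is free of rank $2$ over $R$. After translating the coordinate $u$, the derivative $f'$ is a unit times $Q=u^2-\delta$ with $\delta\in\mathfrak m_R$. Dividing twice by $Q$, write
$$f=f_0+f_1u+Q\,(f_2+f_3u)+Q^2\rho,\qquad f_i\in R,\quad\rho\in R'.$$
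The condition $f'\equiv0\bmod Q$ gives $f_2=0$ and $f_1=-2\delta f_3$. The element $f_3$ is a unit, and after rescaling $u$ we may assume $f_3=1$. Thus
$$f=f_0+u^3-3\delta u+Q^2\rho.$$
For $U=u+Qg$ we have
$$U^3-3\delta U=u^3-3\delta u+Q^2(3g+3ug^2+Qg^3).$$
By Hensel's lemma, the equation $3g+3ug^2+Qg^3=\rho$ has a solution $g\in R'$. Then $U$ is a coordinate, and $f=f_0+U^3-3\delta U$.
\end{proof}

\end{document}
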